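\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cX}{\mathscr{X}}

\begin{document}
\title[Rationality loci and Hilbert irreducibility]{Rationality loci, and the failure of Hilbert irreducibility for rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d$, we construct a one-parameter family of smooth Fano varieties over $\Q$ whose very general fiber is not stably rational, although every fiber over a point of degree at most $d$ is geometrically rational. We also show that every recursively enumerable set of integers is the exact locus of rational fibers in a family of smooth complex Fano varieties.
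\end{abstract}

\maketitle

\section{Introduction}
By the theorems of Nicaise--Shinder \cite{NS} and Kontsevich--Tschinkel \cite{KT}, the stably rational fibers and the rational fibers of a smooth projective family in characteristic zero are parameterized by countable unions of closed subsets of the base. Hassett, Pirutka and Tschinkel \cite{HPT} showed that such a union can be dense without being the whole base. For a family over $\Q$, it could therefore conceivably contain all the rational points. This raises the following question. \emph{If the very general member of a family over an open subset of $\A^1_\Q$ is irrational, is some member over a rational point geometrically irrational?}

The corresponding question for the Picard number has a positive answer. It follows from Hilbert's irreducibility theorem that many fibers over rational points have no more algebraic cohomology classes than the geometric generic fiber; see \cite[\S10.6]{Se}, \cite[\S5]{An} and also \cite{MP}. This covers Noether--Lefschetz loci, which are the source of the rational fibers in \cite{HPT}. For rationality itself, examples over number fields have been found one family at a time, for instance in \cite{CTP,To}. To our knowledge, neither a general theorem nor a counterexample was known.

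The purpose of this article is to answer the question in the negative. For every $d\geq 1$, we construct a family of smooth Fano varieties over a dense open subset of $\A^1_\Q$ such that all fibers over points of degree at most $d$ are geometrically rational, while no fiber over a transcendental point is stably rational, or even retract rational (Theorem \ref{thm:A}). The same construction determines which sets of integers occur as the locus of rational fibers in a complex one-parameter family: they are precisely the recursively enumerable sets (Theorem \ref{thm:B} and Corollary \ref{cor:re}). Our families depend on $d$, and we do not settle whether a family with irrational very general fiber can be rational over \emph{all} algebraic points.

The proof has two parts. The first is a system of quadratic forms over $\C(\xi_1,\ldots,\xi_4)$, depending on parameters $c_j$, that detects relations $\sum n_jc_j=0$ with integer coefficients. We encode integers by endomorphisms of an elliptic curve $E$, following Denef \cite{De}, Kim--Roush \cite{KR} and Eisentr\"ager \cite{Ei}. The difficulty is to compare the endomorphism $n$ with the scalar $n$ by means of homogeneous equations alone. For this we use the classical fact that the endomorphism $n$ multiplies the class of the universal vector extension of $E$ by $n$. A linear relation thus makes a certain cocycle into a coboundary, and the Tsen--Lang theorem turns this coboundary into a zero of our system. The converse is proved by degenerating $E$ to a Tate curve and following a zero across the walls in the skeleton of $E^4$.

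The second part attaches to a system of quadratic forms a family of Fano varieties. They are rational if the system has a non-trivial zero. If it has none, we obstruct rationality by specializing $R$-equivalence to a singular fiber. Specialization to a fiber with few rational points was used by Koll\'ar \cite[\S5]{Ko} to separate $R$-equivalence classes, and Fiammengo and L\"uders \cite{FL} have used $R$-equivalence to prove stable irrationality over $\C$. Degenerations governed by a quadratic form in the normal directions of a subvariety also appear in \cite{BBPZ}.

\smallskip
Section \ref{sec:quad} contains the first part (Theorem \ref{thm:quad}) and Section \ref{sec:fano} the second (Theorem \ref{thm:fano}). They can be read independently. We combine them in Section \ref{sec:app}.

\subsection*{Terminology}
A variety $X$ is \emph{retract rational} if the identity of some dense open subset of $X$ factors through an open subset of a projective space. Stably rational varieties are retract rational. Rationality and retract rationality are insensitive to extensions of algebraically closed base fields.

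A \emph{quadratic map} over a ring $F$ is a tuple $q=(q_1,\ldots,q_\rho)$ of quadratic forms over $F$ in the same variables. When $F$ is a field, we call $q$ \emph{isotropic} if these forms have a common non-trivial zero over $F$, and \emph{anisotropic} otherwise.

\section{Quadratic maps that detect integral linear relations}\label{sec:quad}
\subsection{The statement}
Let $t$ be either the number $5$ or an indeterminate, and put $k_0=\Q(t)$. We consider the elliptic curve
$$E\colon\quad y^2=x(x+1)(x+t)$$
over $k_0$. Its $j$-invariant is not an algebraic integer, so that it has no complex multiplication. We say that an extension $k$ of $k_0$ is \emph{admissible} if it is algebraically closed and complete for a valuation $v$ with value group $\Q$ such that $v(t)>0$ and $v(6)=0$.

\begin{theorem}\label{thm:quad}
Let $\Lambda\subset\Z^r$ be recursively enumerable. There is a quadratic map $q$ over $k_0[c_1,\ldots,c_r,\xi_1,\ldots,\xi_4]$ with the following properties. Let $k$ be an algebraically closed extension of $k_0$, let $c\in k^r$, and let $q_c$ be the resulting quadratic map over $k(\xi)=k(\xi_1,\ldots,\xi_4)$.
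\begin{enumerate}
\item If $\sum_j n_jc_j=0$ for some $n\in\Lambda$, then $q_c$ is isotropic.
\item Assume that $k$ is admissible and that $v(c_j)\geq0$ for all $j$. If $q_c$ is isotropic, then $v(\sum_j n_jc_j)>0$ for some $n\in\Lambda$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. We may assume that \emph{all entries of all elements of $\Lambda$ are non-zero}. Indeed, we can replace $\Lambda$ by the set of vectors $(2n_1+1,\ldots,2n_r+1,1)$ with $n\in\Lambda$ and substitute $c_{r+1}=-(c_1+\cdots+c_r)$; this multiplies $\sum n_jc_j$ by $2$.

\subsection{Integers as endomorphisms}
Put $K_0=k_0(E^4)$ and $K=k(E^4)$. The projections $E^4\to E$ define points $P_1,\ldots,P_4$ of $E(K)$. For $\alpha\in\Z^4$ we write $P_\alpha=\sum\alpha_iP_i$. A rational map $E_k^4\dashrightarrow E_k$ is a homomorphism followed by a translation. Hence every $Q\in E(K)$ lies in $P_\alpha+E(k)$ for a unique $\alpha$, which we call the \emph{linear part} of $Q$. We write $Q\parallel Q'$ if the linear parts of $Q$ and $Q'$ are linearly dependent. The next two lemmas are a projective version of the method of \cite{KR,Ei}.

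\begin{lemma}\label{lem:par}
There is a projective morphism $C\to E^2$ over $k_0$ such that a pair $(Q,Q')\in E(K)^2$ lifts to $C(K)$ if and only if $Q\parallel Q'$.
\end{lemma}
\begin{proof}
The function $f=x-1$ on $E$ has simple zeros. Write $f=f_1/f_0$, where $f_0,f_1$ are sections of a line bundle without common zero, and define $C\subset E^2\times\PP^2$ by
$$f_1(Q)f_0(Q')\,z_1^2+f_0(Q)f_1(Q')\,z_2^2=f_0(Q)f_0(Q')\,z_0^2 .$$
If $Q$ is constant, there is a solution with $z_2=0$, and similarly if $Q'$ is constant. If both are non-constant and $Q\parallel Q'$, then the conic is defined over $k(P_\alpha)$ for some $\alpha$, and it has a point by Tsen's theorem.

If the linear parts are independent, then $(Q,Q')\colon E_k^4\to E_k^2$ is smooth and surjective. Thus $f(Q)$ and $f(Q')$ are part of a regular system of parameters at some point of $E^4_k$. This yields a valuation on $K$ for which their values are independent modulo $2$, so that the conic has no $K$-point.
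\end{proof}

\begin{lemma}\label{lem:T}
There are a projective $K_0$-scheme $T$ and a morphism $T\to E^{4r}_{K_0}$, independent of $k$, such that the image of $T(K)$ consists of the tuples $(Q_{ij})$, $1\leq i\leq4$, $1\leq j\leq r$, for which there is an $n\in\Lambda$ with $Q_{ij}\in n_jP_i+E(k)$ for all $i,j$.
\end{lemma}
\begin{proof}
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Ma}, the set $\Lambda$ is a projection of the set of integer solutions of a finite system of equations of the forms $a=1$, $a+a'=a''$ and $aa'=a''$. For each unknown $a$ of this system, we introduce four points $Q_{1a},\ldots,Q_{4a}$ of $E$ subject to
$$Q_{ia}\parallel P_i,\qquad Q_{1a}+Q_{ia}\parallel P_1+P_i\qquad(1\leq i\leq 4).$$
These conditions say that there is an integer, again denoted by $a$, such that $Q_{ia}\in aP_i+E(k)$ for all $i$. The three types of equations then translate into
$$Q_{1a}-P_1\parallel P_2,\qquad Q_{1a}+Q_{1a'}-Q_{1a''}\parallel P_2,\qquad P_1+Q_{2a}\parallel Q_{1a'}+Q_{2a''}.$$
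We take for $T$ the fibered product of the corresponding pullbacks of $C$.
\end{proof}

\subsection{Construction of the quadratic map}\label{ss:eq}
Let $\lambda$ be the rational function on $E^2$ that gives the slope of the line through two points. With $e_1,\ldots,e_4$ the standard basis of $\Z^4$, we set
$$A=\{e_1,e_2,-e_1-e_2\},\qquad A'=\{e_3,e_4,-e_3-e_4\},\qquad\Delta=A\cup A',$$
and we put $x_\alpha=x(P_\alpha)\in K_0$ for $\alpha\in\Delta$. The group $W=S_3\times\Z/2\Z$ acts on $\Z^4$: the first factor permutes the two triples $A$ and $A'$ simultaneously, and the second exchanges them. It also acts on $K_0$ and on $K$, by the rule $\sigma(P_\alpha)=P_{\sigma\alpha}$.

Our unknowns are a point of $T$, with image $(Q_{ij})$, and a point of a projective space. The homogeneous coordinates of the latter are $g_0$, $(g_\alpha)_{\alpha\in\Delta}$ and auxiliary coordinates $z_i$, a separate set for each of the equations in \eqref{eq:b} and \eqref{eq:c}. We impose
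\begin{gather}
\sum_{\alpha\in A}g_\alpha=g_0\sum_{j=1}^r c_j\lambda(Q_{1j},Q_{2j}),\qquad
\sum_{\alpha\in A'}g_\alpha=g_0\sum_{j=1}^r c_j\lambda(Q_{3j},Q_{4j}),\label{eq:a}\\
g_0^2\pm g_\alpha^2=z_0^2+x_\alpha z_1^2,\label{eq:b}\\
g_\alpha^2\pm g_\beta^2=z_0^2+x_\alpha z_1^2+x_\beta z_2^2+x_\alpha x_\beta z_3^2,\label{eq:c}
\end{gather}
for both signs and all $\alpha\neq\beta$ in $\Delta$. In \eqref{eq:a} we write $\lambda$ as a quotient of two sections of a line bundle and clear the denominators. These do not vanish at points of $T(K)$, because $n_j\neq0$ implies that $(Q_{1j},Q_{2j})$ and $(Q_{3j},Q_{4j})$ are dominant maps to $E^2_k$. The equations define a projective scheme $Y'$ over $K_0[c_1,\ldots,c_r]$. For $c\in k^r$, we call a point of $Y'_c(K)$ a \emph{solution} if, for every $\sigma\in W$,
\begin{equation}\label{eq:d}
\text{the vectors }(\sigma g_0,(\sigma g_\alpha)_\alpha)\text{ and }(g_0,(g_{\sigma\alpha})_\alpha)\text{ are proportional.}
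\end{equation}

Choose a transcendence basis $\xi_1,\ldots,\xi_4$ of $K_0^W$ over $k_0$. Then $K_0$ is a finite separable extension of $k_0(\xi)$, and $K=K_0\otimes_{k_0(\xi)}k(\xi)$. The Weil restriction of $Y'$ to $k_0(\xi)[c_1,\ldots,c_r]$ is projective. Since $W$ acts $k_0(\xi)$-linearly on $K_0$, the $2\times2$ minors expressing \eqref{eq:d} define a closed subscheme $Y$ of this Weil restriction. After a Veronese embedding, $Y$ is cut out by quadrics. We let $q$ be the tuple of their equations, multiplied by a common denominator in $k_0[\xi]$. By construction, \emph{$q_c$ is isotropic over $k(\xi)$ if and only if there exists a solution}.

\begin{proof}[Proof of Theorem \ref{thm:quad}(1)]
For every integer $n\neq0$ there is a function $\varphi_n\in k_0(E)$ such that
\begin{equation}\label{eq:cocycle}
\lambda(nP_1,nP_2)-n\lambda(P_1,P_2)=\sum_{\alpha\in A}\varphi_n(P_\alpha).
\end{equation}
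To see this, embed $k_0$ in $\C$. The addition formula for the Weierstrass zeta function reads $\lambda=-\zeta(a_1)-\zeta(a_2)-\zeta(a_3)$ for $a_1+a_2+a_3=0$. So \eqref{eq:cocycle} holds with $\varphi_n(a)=n\zeta(a)-\zeta(na)$. This is $-1/n$ times the logarithmic derivative of the $n$-th division polynomial, and therefore lies in $k_0(E)$.

Now assume that $\sum n_jc_j=0$ with $n\in\Lambda$. Choose a point of $T(K)$ with $Q_{ij}=n_jP_i$, and set
$$g_0=1,\qquad g_\alpha=\sum_jc_j\varphi_{n_j}(P_\alpha).$$
Then \eqref{eq:a} follows from \eqref{eq:cocycle}, and \eqref{eq:d} is clear. By the Tsen--Lang theorem, the field $k(P_\alpha)$ is $C_1$ and the field $k(P_\alpha,P_\beta)$ is $C_2$. A non-degenerate quadratic form of rank $2^i$ over a $C_i$ field represents every element, so we can also solve \eqref{eq:b} and \eqref{eq:c}.
\end{proof}

\subsection{Monomial valuations and the Tate curve}
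From now on, $k$ is admissible, with residue field $\kappa$. Let $\cM$ be the fraction field of the ring of Laurent series over $k$ in $u=(u_1,\ldots,u_4)$ that converge on all of $(k^\times)^4$. Every $\theta\in\R^4$ defines a valuation $v_\theta$ on $\cM$ by
$$v_\theta\Big(\sum_\mu a_\mu u^\mu\Big)=\min_\mu\,\big(v(a_\mu)+\langle\mu,\theta\rangle\big).$$
Let $M_\theta$ be the saturated sublattice of all $\mu\in\Z^4$ with $\langle\mu,\theta\rangle\in\Q$. The value group $\Gamma_\theta$ of $v_\theta$ satisfies
$$\Gamma_\theta/2\Gamma_\theta=\Z^4/(M_\theta+2\Z^4).$$
We call $\theta$ \emph{generic} if $M_\theta=0$; the residue field of $v_\theta$ is then $\kappa$. We call $\theta$ a \emph{wall point with normal $\nu$} if $M_\theta=\Z\nu\neq0$. In that case the residue field is a rational function field over $\kappa$, generated by the reduction of a scalar multiple of $u^\nu$. Thus the reduction $\overline G(\theta)$ of a point $G\in\PP^N(\cM)$ is a point of $\PP^N(\kappa)$ if $\theta$ is generic, and a morphism $\PP^1_\kappa\to\PP^N_\kappa$ if $\theta$ is a wall point.

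\begin{lemma}\label{lem:wall}
Let $G\in\PP^N(\cM)$ and let $\theta,\theta'$ be generic. There is a sequence $\theta=\theta_0,\theta_1,\ldots,\theta_{2m}=\theta'$, in which generic points and wall points alternate, such that for every odd $i$ the image of $\overline G(\theta_i)$ contains $\overline G(\theta_{i-1})$ and $\overline G(\theta_{i+1})$.
\end{lemma}
\begin{proof}
The points that are neither generic nor wall points form a countable union of affine subspaces of codimension $2$. We can avoid them by joining $\theta$ and $\theta'$ by segments to a third, very general point. It suffices to treat one such segment.

Write $G=\sum_\mu G_\mu u^\mu$ with $G_\mu\in k^{N+1}$, and let $v(G_\mu)$ be the minimum of the valuations of the entries of $G_\mu$. By convergence, only finitely many of the affine functions $v(G_\mu)+\langle\mu,\cdot\rangle$ attain the minimum somewhere on the segment. They take distinct values at generic points. Hence finitely many wall points divide the segment into open intervals, on each of which a single exponent $\mu$ is minimal. At the generic points of such an interval, $\overline G$ is the reduction of the point $G_\mu\in\PP^N(k)$. At a dividing point with normal $\nu$, the minimal exponents lie in a coset of $\Z\nu$, and the two extreme ones are those that are minimal on the adjacent intervals. The corresponding coefficients give the values of the morphism $\overline G$ at $0$ and $\infty$.
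\end{proof}

The curve $E_k$ has multiplicative reduction, and thus a Tate uniformization $k^\times/\varpi^\Z$ with $v(\varpi)>0$; see \cite{Ta}. This embeds $K$ in $\cM$, in such a way that $P_\alpha$ has parameter $u^\alpha$. Set
$$\vartheta(U)=(1-U)\prod_{i\geq1}(1-\varpi^iU)(1-\varpi^i/U),\qquad Z(U)=\frac12-\frac{U\vartheta'(U)}{\vartheta(U)}.$$
Then $\vartheta(\varpi U)=-\vartheta(U)/U$, so that
\begin{equation}\label{eq:quasi}
Z(\varpi U)=Z(U)+1.
\end{equation}

\begin{lemma}\label{lem:tate}\leavevmode
\begin{enumerate}
\item There is an $\varepsilon\in k$ with $v(\varepsilon)=0$ such that the slope of the line through the points with parameters $U_1,U_2,U_3$, where $U_1U_2U_3=1$, equals $\varepsilon(Z(U_1)+Z(U_2)+Z(U_3))$.
\item For $\alpha\in\Delta$, the element $x_\alpha u^\alpha$ is a square in $\cM$.
\item Let $\theta$ be generic or a wall point, and let $\gamma\in k^\times$, $n\in\Z\setminus\{0\}$ and $\alpha\in\Delta$. Then $v_\theta(Z(\gamma u^{n\alpha}))\geq0$, and the reduction of $Z(\gamma u^{n\alpha})$ lies in $\kappa$ unless $\alpha\in M_\theta$.
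\end{enumerate}
\end{lemma}
\begin{proof}
(1) For Tate's Weierstrass equation, after completing the square, this holds with $\varepsilon=1$: it is the addition formula for $\zeta$ used above, written as an identity of series in $\varpi$. Both Tate's equation and ours are integral with unit invariant $c_4$. They therefore differ by an integral change of coordinates, which multiplies slopes by a unit.

(2) The $2$-torsion point $(0,0)$ reduces to the node, so that it has a parameter $b$ with $b^2=\varpi$. The function $U^{-1}\vartheta(U/b)^2/\vartheta(U)^2$ is invariant under $U\mapsto\varpi U$ and has the same divisor as $x$. It is thus a constant multiple of $x$.

(3) Put $U=\gamma u^{n\alpha}$. By \eqref{eq:quasi} we may assume that $0\leq v_\theta(U)<v(\varpi)$. Then $Z(U)-\frac12-U/(1-U)$ has positive valuation. If $v_\theta(U)>0$, it follows that $Z(U)$ reduces to $\frac12$. If $v_\theta(U)=0$, then $\alpha\in M_\theta$ and the reduction of $U$ is non-constant, so that $1-U$ is a unit.
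\end{proof}

The next lemma explains the role of \eqref{eq:b} and \eqref{eq:c}. Together with Lemma \ref{lem:wall}, it is a version in several variables of an argument that appears in work of Scavia, Tschinkel and Zhang \cite[Proposition 3.1]{STZ}.

\begin{lemma}\label{lem:square}
Let $\theta$ be a wall point with normal $\nu$, and let $g,g'\in\cM$ be units for $v_\theta$. Let $S\subset\Delta$ be such that $\nu$ and the elements of $S$ form a linearly independent family modulo $2$. If both $g^2+g'^2$ and $g^2-g'^2$ are represented over $\cM$ by $\bigotimes_{\alpha\in S}\langle1,x_\alpha\rangle$, then the reduction of $g'/g$ lies in $\kappa$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:tate}(2), the values of the coefficients of this diagonal form are distinct in $\Gamma_\theta/2\Gamma_\theta$. So if the form represents a unit, the term with coefficient $1$ strictly dominates the others, and the unit reduces to a square. Suppose that the reduction $h$ of $g'/g$ is non-constant. Then $g^2\pm g'^2$ are units, and $1-h^4$ is a square in $\kappa(\PP^1)$. This gives a non-constant map from $\PP^1_\kappa$ to a curve of genus one, which is impossible.
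\end{proof}

\subsection{Recovering the linear relation}
\begin{proof}[Proof of Theorem \ref{thm:quad}(2)]
Take a solution in the sense of Section \ref{ss:eq}, and let $n\in\Lambda$ be the vector given by Lemma \ref{lem:T}. The forms on the right hand sides of \eqref{eq:b} and \eqref{eq:c} are anisotropic over $\cM$, as one sees at a generic $\theta$ from Lemma \ref{lem:tate}(2). Hence the coordinates $g_0,g_\alpha$ are not all zero, and they define a point $G\in\PP^6(\cM)$.

The point $Q_{ij}$ has a parameter $\gamma_{ij}u_i^{n_j}$ with $\gamma_{ij}\in k^\times$. For $\alpha\in\Delta$ we put $\gamma_{\alpha j}=\prod_i\gamma_{ij}^{\alpha_i}$ and
$$Z_\alpha=\varepsilon\sum_jc_jZ(\gamma_{\alpha j}u^{n_j\alpha}),\qquad h_\alpha=g_\alpha-g_0Z_\alpha,\qquad H=(g_0:(h_\alpha)_\alpha)\in\PP^6(\cM).$$
By Lemma \ref{lem:tate}(1), the equations \eqref{eq:a} say that $H$ lies in the linear space
\begin{equation}\label{eq:sum}
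\sum_{\alpha\in A}h_\alpha=\sum_{\alpha\in A'}h_\alpha=0.
\end{equation}
In this linear space over $\kappa$, let $D$ be the line where $g_0$ and the coordinates indexed by $A'$ vanish, and let $D'$ be the line where $g_0$ and the coordinates indexed by $A$ vanish. These two lines are disjoint.

At a generic point or a wall point, we scale the coordinates of $G$ so that their minimal valuation is $0$, and we denote reductions by a bar. Since $v(c_j)\geq0$, the $Z_\alpha$ are integral by Lemma \ref{lem:tate}(3). So the same scaling normalizes $H$, and $\overline h_\alpha=\overline g_\alpha-\overline g_0\overline Z_\alpha$. In particular, $\overline H=\overline G$ whenever $\overline g_0=0$.

\smallskip\noindent\emph{Step 1: at a wall point $\theta$, the morphism $\overline H(\theta)$ is constant, or its image lies in $D$ or in $D'$.}
Let $\nu$ be the normal. It is primitive, and hence non-zero modulo $2$.

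Assume first that $\overline g_0\neq0$; we may then take $g_0=1$. Let $\alpha\in\Delta$ with $\alpha\not\equiv\nu$ modulo $2$. Then $\overline g_\alpha$ is constant by \eqref{eq:b} and Lemma \ref{lem:square}, and $\overline Z_\alpha$ is constant by Lemma \ref{lem:tate}(3). The elements of $\Delta$ are distinct modulo $2$, so all the $\overline h_\alpha$ are constant with at most one exception. By \eqref{eq:sum}, there is no exception.

Assume next that $\overline g_0=0$ and that the image of $\overline H=\overline G$ lies neither in $D$ nor in $D'$. Since $A$ and $A'$ play symmetric roles, we may suppose that $(\nu_1,\nu_2,0,0)$ is non-zero modulo $2$. It is then congruent to a unique $\alpha_0\in A$. Choose $\beta\in A'$ with $\overline g_\beta\neq0$, and take $g_\beta=1$. For every $\alpha\in\Delta\setminus\{\alpha_0,\beta\}$, the vectors $\nu,\alpha,\beta$ are independent modulo $2$, so that $\overline g_\alpha$ is constant by \eqref{eq:c} and Lemma \ref{lem:square}. By \eqref{eq:sum}, the same holds for $\overline g_{\alpha_0}$.

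\smallskip\noindent\emph{Step 2: the point $\overline H(\theta)$ is the same for all generic $\theta$, and it satisfies $\overline g_0\neq0$.}
Let $\Omega$ be the set of points $\overline H(\theta)$ with $\theta$ generic. By Step 1 and Lemma \ref{lem:wall}, the set $\Omega$ is a single point, or is contained in $D$, or is contained in $D'$. If our claim fails, then $\overline g_0$ vanishes on all of $\Omega$, and $\Omega$ is also the set of points $\overline G(\theta)$ with $\theta$ generic.

The action of $\sigma\in W$ on $K$ extends to $\cM$ by $u^\mu\mapsto u^{\sigma\mu}$, and this automorphism permutes the generic valuations $v_\theta$. By \eqref{eq:d}, the set $\Omega$ is therefore stable under the permutation action of $W$ on the coordinates. As $W$ exchanges $D$ and $D'$, it follows that $\Omega$ is a single point. This point is an $S_3$-stable line in the sum of two copies of the standard two-dimensional representation of $S_3$ over $\kappa$. That representation is irreducible because $6\neq0$ in $\kappa$, and we have reached a contradiction.

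\smallskip\noindent\emph{Step 3.}
By Step 2, the function $h=g_{e_1}/g_0-Z_{e_1}$ is integral at all generic $\theta$, with a reduction that does not depend on $\theta$. The automorphism $u_1\mapsto\varpi u_1$ of $\cM$ permutes the generic valuations and fixes $K$. By \eqref{eq:quasi}, it maps $h$ to $h-\varepsilon\sum_jn_jc_j$. We conclude that $v(\sum_jn_jc_j)>0$.
\end{proof}

\section{Fano varieties attached to a quadratic map}\label{sec:fano}
\subsection{Reminders on $R$-equivalence and complete intersections}
All fields in this section have characteristic zero. For a proper scheme $X$ over a field $F$, \emph{$R$-equivalence} is the equivalence relation on $X(F)$ generated by the pairs $(\phi(0),\phi(\infty))$, where $\phi\colon\PP^1_F\to X$ is an $F$-morphism. We need two known facts.
\begin{itemize}
\item[(R1)] If $X$ is smooth, projective and retract rational over $F$, then for every extension $F'/F$, any two points of $X(F')$ are $R$-equivalent; see \cite[Lemmas 2.13 and 2.16]{FL}.
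\item[(R2)] If $\cX$ is a proper scheme over a discrete valuation ring, then $R$-equivalent rational points of the generic fiber have $R$-equivalent reductions in the special fiber; see \cite{Ko} or \cite[Lemma 2.8]{FL}.
\end{itemize}
The following two lemmas are classical; we include their short proofs.

\begin{lemma}\label{lem:bertini}
Let $V$ be a finite-dimensional space of sections of a line bundle on a smooth variety, with base locus $\Pi$, and let $\Phi$ be any $\rho$-tuple of sections of this bundle. Assume that at every geometric point of $\Pi$, the differentials of the elements of $V$ span a space of dimension at least $\dim\Pi+\rho$. Then for general $\Psi\in V^\rho$, the zero scheme of $\Phi+\Psi$ is smooth of codimension $\rho$ at each of its points.
\end{lemma}
\begin{proof}
Away from $\Pi$, the universal zero scheme is an affine bundle over a smooth variety, and generic smoothness applies. At a point of $\Pi$ where $\Phi$ vanishes, the $\Psi$ for which the differential of $\Phi+\Psi$ has rank less than $\rho$ form a subset of codimension at least $\dim\Pi+1$. So a general $\Psi$ lies in none of these subsets.
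\end{proof}

\begin{lemma}\label{lem:rat}
Let $X\subset\PP^M_F$ be a smooth complete intersection of $\rho$ quadrics, with $M\geq2\rho$. If $X$ contains a linear space of dimension $\rho-1$ defined over $F$, then $X$ is rational over $F$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the quadratic map defining $X$, let $b$ be its polar bilinear map, and let $I\subset F^{M+1}$ be a subspace of dimension $\rho$ on which $\Phi$ vanishes. Over an algebraic closure, let $\mu$ be a non-zero linear form on the target of $\Phi$. By smoothness, $\mu\circ b(p,\cdot)\neq0$ for every non-zero $p\in I$. Hence the vectors $z$ such that $\mu\circ b(\cdot,z)$ vanishes on $I$ form a subspace of codimension $\rho$. As $\mu$ varies in $\PP^{\rho-1}$, these subspaces sweep out a proper closed subset. So for general $z$, the map $b(\cdot,z)\colon I\to F^\rho$ is bijective, and the equation $\Phi(z+p)=\Phi(z)+b(p,z)=0$ has a unique solution $p\in I$. Since $X$ is integral, projection from the linear space maps $X$ birationally onto $\PP_F^{M-\rho}$.
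\end{proof}

\subsection{Construction of the family}\label{ss:family}
Let $q=(q_1,\ldots,q_\rho)$ be a quadratic map in $a$ variables over $k_0[c_1,\ldots,c_r,\xi_1,\ldots,\xi_4]$. Adding a new variable $z$ and the new form $z^2$ does not affect isotropy, so we may assume that $a\geq4$ and $\rho\geq 1$. Using an extra variable $x_0$, we make the coefficients of $q$ homogeneous of a common degree $\delta$ in $(x_0,\xi)$. Let $l>\rho$ be an integer and put
$$e=l+5,\qquad m=l+e,\qquad N=4+m+e=3e-1,\qquad M=la.$$
Since $N=3l+14$ and $a\geq4$, we can fix $l$ so large that
\begin{equation}\label{eq:large}
(l-\rho)a\geq N+\rho a+\rho,\qquad N\geq\rho(\delta+7),\qquad M\geq2\rho .
\end{equation}

Let $(x_0:\xi_1:\cdots:\xi_4:y_1:\cdots:y_m:y'_1:\cdots:y'_e)$ be coordinates on $\PP^N$, and let $B_0\cong\PP^4$ be the subspace $y=y'=0$. We choose general cubic forms $f_1,\ldots,f_e$ over $\Q$ that vanish on $B_0$, and we denote their zero scheme by $B$. By Lemma \ref{lem:bertini}, it is a smooth complete intersection of dimension $m+4$. Its canonical bundle is trivial, so \emph{$B$ is not geometrically uniruled}. Moreover, the matrix $(\partial f_i/\partial y'_j)$ is invertible at the generic point of $B_0$. Thus, on the chart $x_0=1$, the functions $y_1,\ldots,y_m$ form a regular system of parameters of $\mathcal O_{B,B_0}$.

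We write the coordinates on $\PP^M$ as $(z_1:\cdots:z_l:w)$, where each $z_j$ is a vector of $a$ variables. Let $o$ be the point $(0:\cdots:0:1)$, and let $p_0$ be the vector $(1,0,\ldots,0)$ of length $a$. Then
$$\Phi_c=x_0^6\sum_{j=1}^ly_j\,q_c(z_j)+w^2\sum_{i=1}^ey_{l+i}\,f_i^2\,q_c(p_0)$$
is a $\rho$-tuple of forms of bidegree $(\delta+7,2)$ on $\PP^N\times\PP^M$. Let $V$ be the space of forms of this bidegree that vanish on
$$\Pi_1=\PP^N\times\{z_{\rho+1}=\cdots=z_l=0,\ w=0\}\qquad\text{and}\qquad\Pi_2=\PP^N\times\{o\}.$$
For $(c,\Psi)\in\A^r\times V^\rho$ we define
$$X_{c,\Psi}=\{\Phi_c+\Psi=0\}\subset\PP^N\times\PP^M .$$
All of these schemes contain $B\times\{o\}$. Let $\cU$ be the open $k_0$-subscheme of $\A^r\times V^\rho$ over which $X_{c,\Psi}$ is smooth of codimension $\rho$.

\begin{prop}\label{prop:smooth}
The projection $\cU\to\A^r$ is surjective. The schemes $X_{c,\Psi}$ form a smooth projective family of Fano varieties over $\cU$.
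\end{prop}
\begin{proof}
The base locus of $V$ is $\Pi_1\cup\Pi_2$, which has dimension $N+\rho a-1$. At each of its points, the span of the differentials of $V$ contains those of the $(l-\rho)a$ entries of $z_{\rho+1},\ldots,z_l$. The first assertion thus follows from Lemma \ref{lem:bertini} and \eqref{eq:large}. Over $\cU$, the fibers are positive-dimensional complete intersections of ample divisors, and hence geometrically connected. Their anticanonical bundle $\mathcal O(N+1-\rho(\delta+7),M+1-2\rho)$ is ample by \eqref{eq:large}.
\end{proof}

\subsection{Rational and irrational fibers}
\begin{theorem}\label{thm:fano}
Let $k$ be an algebraically closed extension of $k_0$, and let $c\in k^r$.
\begin{enumerate}
\item If $q_c$ is isotropic over $k(\xi)$, then $X_{c,\Psi}$ is rational for every $\Psi$ such that $(c,\Psi)\in\cU(k)$.
\item Assume that $q_c$ is anisotropic over $k(\xi)$. Let $(c(\tau),\Psi(\tau))$ be a $k[\![\tau]\!]$-point of $\A^r\times V^\rho$ that reduces to $(c,0)$ and maps the generic point into $\cU$. Then the geometric generic fiber of $X_{c(\tau),\Psi(\tau)}$ is not retract rational.
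\end{enumerate}
\end{theorem}
\begin{proof}
(1) Put $F=k(\PP^N)$. The generic fiber of $X_{c,\Psi}\to\PP^N$ is a smooth complete intersection of $\rho$ quadrics in $\PP^M_F$. Let $p$ be a non-trivial zero of $q_c$ over $k(\xi)\subset F$. The conditions
$$z_1,\ldots,z_\rho\in Fp,\qquad z_{\rho+1}=\cdots=z_l=0,\qquad w=0$$
define a linear space of dimension $\rho-1$ on which both $\Phi_c$ and $\Psi$ vanish. By Lemma \ref{lem:rat}, the generic fiber is rational over $F$, so that $X_{c,\Psi}$ is rational over $k$.

(2) Let $L=k(B)$, and let $\eta\in B(L)$ be the generic point. On the chart $x_0=1$, consider the quadratic map in $ma$ variables
$$\Theta(z_1,\ldots,z_m)=\sum_{j=1}^my_j\,q_c(z_j).$$
We first show that $\Theta$ is anisotropic over $L$. The parameters $y_1,\ldots,y_m$ of $\mathcal O_{B,B_0}$ define a valuation $v$ on $L$ with residue field $k(\xi)$, such that the $v(y_j)$ form a basis of the value group $\Z^m$. Extend $v$ to vectors by taking the minimum over the entries. As $q_c$ is anisotropic over the residue field, we have $v(y_jq_c(z_j))=v(y_j)+2v(z_j)$ for every non-zero $z_j\in L^a$. These values lie in distinct classes modulo $2$. Hence $\Theta$ has no non-trivial zero over $L$.

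Next, we claim that every $L$-morphism $\phi\colon\PP^1_L\to X_{c,0}\times_kL$ with $\phi(0)=(\eta,o)$ is constant. On the chart $x_0=w=1$, the equations of $X_{c,0}$ are
$$\Theta(z_1,\ldots,z_l,f_1p_0,\ldots,f_ep_0)=0.$$
The pullback of $\Theta$ under $\phi$ has coefficients in the local ring of $\PP^1_L$ at $0$, and its reduction is anisotropic. It is therefore anisotropic over $L(\PP^1)$. This forces all the $z_j$ and $f_i$ to vanish along $\phi$, so that $\phi$ factors through $B_L\times\{o\}$. The corresponding rational map $B_k\times\PP^1\dashrightarrow B_k$ is dominant, because $\phi(0)=\eta$. Since $B_k$ is not uniruled, $\phi$ is constant. Thus $(\eta,o)$ is alone in its $R$-equivalence class in $X_{c,0}(L)$.

Now suppose that the geometric generic fiber of $\cX=X_{c(\tau),\Psi(\tau)}$ is retract rational. After extracting a root of $\tau$, the generic fiber is retract rational over $k(\!(\tau)\!)$. Choose $b\in B(k)$. The points $(\eta,o)$ and $(b,o)$ define constant sections of $\cX$ over $L[\![\tau]\!]$. They are $R$-equivalent over $L(\!(\tau)\!)$ by (R1), and hence in $X_{c,0}(L)$ by (R2). This is a contradiction, since $\eta\neq b$.
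\end{proof}

\section{Applications to rationality loci}\label{sec:app}
Fix an integer $d\geq1$. We identify $\Z^{d+1}$ with the set of integer polynomials of degree at most $d$, and we put $c(s)=(1,s,\ldots,s^d)$. The sum $\sum n_jc_j(s)$ is then the value at $s$ of the polynomial $n$.

\subsection{Failure of Hilbert irreducibility}
\begin{theorem}\label{thm:A}
For every $d\geq1$, there are a dense open subscheme $U$ of $\A^1_\Q$ and a smooth projective family of Fano varieties $\cX\to U$ with the following properties.
\begin{enumerate}
\item For every $s\in U(\overline\Q)$ with $[\Q(s):\Q]\leq d$, the fiber $\cX_s$ is rational over $\overline\Q$.
\item For every transcendental $s\in\C$, the complex variety $\cX_s$ is not retract rational. In particular, it is not stably rational.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $t=5$, so that $k_0=\Q$, and let $\Lambda\subset\Z^{d+1}$ be the set of primitive vectors. Let $q$ be given by Theorem \ref{thm:quad}, and apply the construction of Section \ref{ss:family} to $q$. Choose a monic polynomial $\chi\in\Z[s]$ of degree $d+1$ that is irreducible modulo $5$. By Proposition \ref{prop:smooth}, there is a $\Psi\in V^\rho$ with rational coefficients such that $(c(0),\chi(0)\Psi)\in\cU$. We let $U$ be the inverse image of $\cU$ under $s\mapsto(c(s),\chi(s)\Psi)$, and we set
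$$\cX_s=X_{c(s),\chi(s)\Psi}.$$

A number $s$ of degree at most $d$ is a root of an element of $\Lambda$. Hence (1) follows from Theorems \ref{thm:quad}(1) and \ref{thm:fano}(1).

To prove (2), we use the admissible field $k=\C_5$. Let $s_0\in k$ be a root of $\chi$. It is integral, and its reduction has degree $d+1$ over $\mathbb F_5$. Consequently, every element of $\Lambda$ takes a unit value at $s_0$. By Theorem \ref{thm:quad}(2), the map $q_{c(s_0)}$ is anisotropic over $k(\xi)$. Since $\chi(s_0)=0$, Theorem \ref{thm:fano}(2) applies to the arc $s=s_0+\tau$. The element $s_0+\tau$ is transcendental over $\Q$, so we find that the geometric generic fiber of $\cX\to U$ is not retract rational. Every fiber over a transcendental complex number is a base change of this fiber.
\end{proof}

\begin{remark}
Let $\mathscr Y\to U$ be any smooth projective family over $\Q$. By \cite[\S10.6]{Se} and \cite[\S5]{An}, there are infinitely many $s\in U(\Q)$ such that every algebraic cohomology class on the geometric fiber $\mathscr Y_s$ has a finite monodromy orbit. The rationality of the fibers in Theorem \ref{thm:A} is therefore not governed by the appearance of extra algebraic classes, either in $\cX$ or in any such auxiliary family.
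\end{remark}

\subsection{Recursively enumerable rationality loci}
With transcendental coefficients at our disposal, we can control every fiber.

\begin{theorem}\label{thm:B}
Let $\Lambda$ be a recursively enumerable set of non-zero integer polynomials of degree at most $d$, and let $\Sigma\subset\overline\Q$ be the set of their roots. There are an open subscheme $U$ of $\A^1_\C$ containing $\overline\Q$ and a smooth projective family of Fano varieties $\cX\to U$ such that $\cX_s$ is rational for all $s\in\Sigma$, and is not retract rational for any $s\in U(\C)\setminus\Sigma$.
\end{theorem}
\begin{proof}
Let $t$ be an indeterminate, let $q$ be given by Theorem \ref{thm:quad}, and apply the construction of Section \ref{ss:family}. Let $\Psi$ be the generic point of $V^\rho$. We write $\Q(t,\Psi)$ for the purely transcendental field generated by $t$ and the coordinates of $\Psi$. An embedding $\iota\colon\Q(t,\Psi)\to\C$ yields a complex family $\cX^\iota_s=X_{c(s),\Psi}$. Let $U^\iota\subset\A^1_\C$ be the open set where $(c(s),\Psi)\in\cU$. For $s\in\Sigma\cap U^\iota$, the fiber $\cX^\iota_s$ is rational by Theorems \ref{thm:quad}(1) and \ref{thm:fano}(1).

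We say that $s\in\C$ is \emph{independent of $\iota$} if the images of $t$ and of the coordinates of $\Psi$ are algebraically independent over $\Q(s)$. Such an $s$ lies in $U^\iota$, by Proposition \ref{prop:smooth}. In particular, $U^\iota$ contains $\overline\Q$.

We claim that $\cX^\iota_s$ is not retract rational if $s\notin\Sigma$ is independent of $\iota$. Let $\kappa$ be an algebraic closure of $\Q(s,\Psi)$, and let $k$ be the completion of an algebraic closure of $\kappa(\!(t)\!)$. This field is admissible, and its valuation is trivial on $\Q(s)$. By Theorem \ref{thm:quad}(2), the map $q_{c(s)}$ is anisotropic over $k(\xi)$. The element $t$ and the coordinates of $\tau\Psi$ are algebraically independent over $\Q(s)$ in $k(\!(\tau)\!)$. Hence the arc $(c(s),\tau\Psi)$ satisfies the hypotheses of Theorem \ref{thm:fano}(2). Moreover, its geometric generic fiber and $\cX^\iota_s$ are base changes of the same variety over $\Q(s)(t,\Psi)$ to algebraically closed fields. This proves the claim.

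Finally, choose two embeddings $\iota_1$ and $\iota_2$ whose images are algebraically independent over $\Q$. If $s$ is not independent of $\iota_i$, then it is transcendental over $\Q$ and algebraic over the image of $\iota_i$. This cannot happen for both values of $i$. We take $U=U^{\iota_1}\cap U^{\iota_2}$ and $\cX=\cX^{\iota_1}\times_U\cX^{\iota_2}$. If a product of two complex varieties is retract rational, then so is each factor, as one sees by fixing a general point of the other factor. The family $\cX$ thus has the required properties.
\end{proof}

\begin{corollary}\label{cor:re}
For a subset $\Sigma\subset\Z$, the following are equivalent.
\begin{enumerate}
\item The set $\Sigma$ is recursively enumerable.
\item There is a smooth projective family $\cX$ over an open subscheme $U\supset\Z$ of $\A^1_\C$ such that $\Sigma=\{s\in U(\C)\mid\cX_s\text{ is rational}\}$.
\end{enumerate}
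\end{corollary}
\begin{proof}
If (1) holds, apply Theorem \ref{thm:B} to the polynomials $s-n$ with $n\in\Sigma$. Conversely, a family as in (2) is defined over the algebraic closure $k\subset\C$ of a finitely generated field, and $k$ is a computable field. For $n\in\Z$, the fiber $\cX_n$ is rational over $\C$ if and only if it is rational over $k$. We can therefore enumerate $\Sigma$ by searching for pairs of mutually inverse rational maps over $k$.
\end{proof}

\subsection{Examples}
\begin{example}
Taking $\Sigma=\Z$, we obtain a family of smooth Fano varieties whose rationality locus is infinite, closed and discrete in the analytic topology. Likewise, there is a family whose fiber over $s$ is rational exactly when $s$ is a prime number, and one whose fiber is rational exactly when $s\in\Q$.
\end{example}

\begin{example}
Let $\Sigma\subset\Z$ be recursively enumerable but not recursive. We obtain a single one-parameter family of smooth Fano varieties, defined over a finitely generated subfield of $\C$, for which no algorithm decides from $n\in\Z$ whether $\cX_n$ is rational. The same family serves for stable rationality and for retract rationality.
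\end{example}

\begin{remark}
The bound $d$ enters our construction through the number $r$ of terms in Theorem \ref{thm:quad}, and we do not know how to remove it. It remains open whether there is a smooth projective family over $\overline\Q$ in which all closed fibers are rational and the geometric generic fiber is not.
\end{remark}

\end{document}
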